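\documentclass[12pt,letterpaper,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ep}{\epsilon}
\newcommand{\bOm}{\overline{\Omega}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Resurgence of the refined topological string and the BPS structure of local $\PP^2$}
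\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Stokes constants of the topological string on local $\PP^2$ are its generalized Donaldson-Thomas invariants. More precisely, the refined free energy is resurgent at every point of the stringy K\"ahler moduli space, in every frame and for every value $b>0$ of the refinement parameter. Its Stokes automorphisms are products of Faddeev quantum dilogarithms whose exponents are the refined Donaldson-Thomas invariants of the corresponding stability condition. This settles, for local $\PP^2$, conjectures of Gu-Mari\~no, Iwaki-Mari\~no and Alexandrov-Mari\~no-Pioline. For $b=1$ the free energy is the all-genus Gromov-Witten potential, and we also obtain its large genus asymptotics.
\end{abstract}

\tableofcontents

\section{Introduction}

String theory attaches two enumerative theories to a Calabi-Yau (CY) threefold. The Gromov-Witten (GW) invariants are collected in the free energies $F_g$, which are functions on the K\"ahler moduli space. Together they form the topological string series $\sum_g\lambda^{2g-2}F_g$, which is expected to diverge. The generalized Donaldson-Thomas (DT) invariants count BPS states, that is, objects of the derived category that are semistable for a Bridgeland stability condition \cite{Br07}. They jump along walls, as prescribed by Kontsevich-Soibelman and Joyce-Song \cite{KS,JS}.\\

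Wall-crossing also has an analytic meaning. Gaiotto, Moore and Neitzke (GMN) read the DT invariants as the jumps of twistor coordinates on a hyperk\"ahler manifold \cite{GMN}. The conformal limit of their equations \cite{Ga} led Bridgeland to a Riemann-Hilbert problem \cite{BrRH}, whose tau-function for the resolved conifold recovers the GW potential \cite{BrCon}. Alim, Saha and Tulli \cite{AST} constructed the GMN geometry of the resolved conifold and compared its conformal limit with the Faddeev quantum dilogarithm; see also \cite{AP21}. They point out that such constructions need the BPS spectrum as input, and suggest that topological string theory could supply it. For the resolved conifold this was achieved by Borel summation in \cite{ASTT}, and Bridgeland's results were recently extended to flopping contractions \cite{Ko}. In these geometries all BPS states are mutually local, so no wall-crossing takes place.\\

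For a general CY threefold there is a precise conjecture. It grew out of the study of trans-series solutions of the holomorphic anomaly equations by Couso-Santamar\'ia, Edelstein, Schiappa and Vonk \cite{CESV} and by Gu and Mari\~no \cite{GM}. It was formulated in terms of Stokes automorphisms by Iwaki and Mari\~no \cite{IM}, and extended to the refined topological string by Alexandrov, Mari\~no and Pioline \cite{AMP}. The conjecture says that the free energy is resurgent, that its Borel singularities lie at central charges, that the behavior at each singularity is given by a universal formula, and that the Stokes constants are the DT invariants. Its compatibility with wall-crossing and with monodromy has been analyzed in \cite{DK,GCG}. Once the threefold contains a compact divisor, the identification with DT invariants has rested on formal arguments, special charges and numerical tests; see the review \cite{Gu}.\\

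The purpose of this work is to prove the conjecture for local $\PP^2$, which has been its main testing ground. Here the BPS spectrum is infinite and mutually non-local, and it undergoes infinitely many wall-crossings \cite{BDLP}.\\

Our approach reverses the usual order. We start from the DT invariants and construct holomorphic functions on sectors that have the conjectured jumps. Only afterwards do we show that their asymptotic expansion is the topological string. Writing $\lambda=2\pi\ep$, the argument rests on three observations.
\begin{itemize}
\item A change of frame is a Gaussian integral with parameter $\ep^2$. It can therefore be realized up to errors $O(e^{-c/|\ep|^2})$, which are smaller than the contribution $e^{-A/\ep}$ of any BPS state.
\item The wall-crossing formula is the cocycle condition needed to glue the jumps over the moduli space. At a conifold point it also forces the poles of the double Gamma function to cancel.
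\item The glued problem is a small perturbation of the Cousin problem for the trivial line bundle on $\PP^1$, so it has a unique normalized solution.
\end{itemize}
The idea of producing resurgent series by gluing along a wall-crossing structure is due to Kontsevich and Soibelman \cite{KS20}. A description of topological string partition functions by gluing was proposed by Coman, Longhi and Teschner \cite{CLT}. The action of wall-crossing on wave functions that we use goes back to Fock-Goncharov \cite{FG} and Alexandrov-Pioline \cite{AP15}.\\

We should state the scope of the result. For $b=1$ it is a theorem about GW invariants, because of the modularity theorem of Coates-Iritani \cite{CI} and the conifold gap theorem of Brini \cite{Bri}. For $b\neq1$ we take the refined free energy to be the B-model series of \cite{KW,HK,AMP}, defined by the anomaly equations and the refined gap condition. We prove endless analytic continuation of the Borel transform and compute all alien derivatives, but we make no claim about growth at infinity in the Borel plane. Finally, as in \cite{AST}, multiples of the class of a point are flavor charges and are left out. On the GW side this amounts to omitting the constant maps.\\

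\textbf{Outline and main results:}\\

In Section \ref{sec:bps} we recall the stability conditions $\sigma_\tau$, $\tau\in\HH$, of local $\PP^2$, with central charges $Z_\gamma$ and refined DT invariants $\bOm_\tau(\gamma,y)$. We isolate the properties that we need in the notion of a BPS geometry of rank one. In Section \ref{sec:pf} we attach to such a geometry a series
\begin{equation}
f=e^F,\qquad F=\sum_{g\geq2}F_g\,(2\pi\ep)^{2g-2},
\end{equation}
and first order differential operators $x_\gamma$ that quantize $-A_\gamma/\ep$, where $A_\gamma:=-2\pi iZ_\gamma$. In Section \ref{sec:rh} we solve the gluing problem. In Section \ref{sec:res} we deduce resurgence for every BPS geometry of rank one. For local $\PP^2$ the result reads as follows.\\

\textbf{Theorem} \ref{main}: Fix $b>0$, $\tau\in\HH$ and a frame at $\tau$. The Borel transforms of $F$ and $f$ converge. For every $L>0$ they continue along all paths of length less than $L$ that avoid the finite set of sums
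\begin{equation}
\sum_i b^{\pm1}A_{\gamma_i}\qquad\text{with}\qquad\bOm_\tau(\gamma_i,y)\neq0,\quad\sum_i|b^{\pm1}A_{\gamma_i}|<L .
\end{equation}
The Stokes automorphism of any ray $\ell$ acts on $f$ as the wall-crossing operator $S_\ell$. Away from the walls this operator is
\begin{equation}
S_\ell=\prod_{A_\gamma\in\ell}\ \prod_{n\in\Z}\Phi_b\Big(\frac{x_\gamma}{2\pi}+\frac{in}{2}(b-b^{-1})\Big)^{-\Omega_n(\gamma)},
\end{equation}
where $\Phi_b$ is the Faddeev quantum dilogarithm and $\sum_n\Omega_n(\gamma)y^n$ is the refined BPS index of $\gamma$ for $\sigma_\tau$.\\

In particular, the GW potential knows the numerical DT invariants $\bOm_\tau(\gamma)=\bOm_\tau(\gamma,1)$ of objects of every rank.\\

\textbf{Corollary} \ref{gw}: Let $F_g$ be the GW potentials of local $\PP^2$ without constant maps, continued to $\HH$. Then for all $\tau\in\HH$ and $\omega\in\C^\times$ the alien derivative at $\omega$ satisfies
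\begin{equation}
\Delta_\omega F=-\frac1\ep\sum_{\gamma=(r,d,\ch_2):\,A_\gamma=\omega}\bOm_\tau(\gamma)\,Z_\gamma(\tau)\,e^{3\pi ir(r\tau-d)}+O(1).
\end{equation}

In Corollary \ref{asym} we derive the asymptotics of $F_g(\tau)$ as $g\to\infty$ for every $\tau$, including the orbifold point $[\C^3/\Z_3]$.

\section{Local $\PP^2$ and its BPS structure}\label{sec:bps}

\subsection{Local $\PP^2$}\label{sec:p2}

Local $\PP^2$ is the total space of $\mathcal O(-3)\to\PP^2$. Consider its bounded derived category of coherent sheaves supported on the zero section. We write classes in the Grothendieck group as Chern characters $\gamma=(r,d,\ch_2)$ on $\PP^2$. The Euler form is
\begin{equation}
\langle\gamma,\gamma'\rangle=3(rd'-r'd),
\end{equation}
and its kernel is spanned by the class $\delta$ of a point. For $\tau$ in the upper half-plane $\HH$ put
\begin{equation}\label{periods}
Z_\gamma(\tau)=-rT_D+dT-\ch_2,\qquad
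\begin{pmatrix}T\\T_D\end{pmatrix}=\begin{pmatrix}-1/2\\1/3\end{pmatrix}+\int_{\tau_o}^\tau\begin{pmatrix}1\\u\end{pmatrix}\frac{\eta(u)^9}{\eta(3u)^3}\,\dd u,
\end{equation}
where $\tau_o=-\frac12+\frac{i}{2\sqrt3}$ is the orbifold point. We use the following known results.

\begin{itemize}
\item Stability conditions \cite{Br06,BM}, in the notation of \cite{BDLP}: there is a holomorphic family of stability conditions $\sigma_\tau$ with central charge \eqref{periods}, satisfying the support property. It is equivariant for an action of $\Gamma_1(3)$ by autoequivalences. The heart at $\tau_o$ has finite length, with spherical simple objects
\begin{equation}
E_0=\mathcal O,\qquad E_1=\Omega^1(1)[1],\qquad E_2=\mathcal O(-1)[2]
\end{equation}
of central charge $-1/3$. Its simple tilts again have finite length and three spherical simple objects. The central charge of $\mathcal O$ tends to zero at the cusp $\tau=0$. For $\im\tau\gg0$, up to the action of $\widetilde{\mathrm{GL}}{}^+(2,\R)$, $\sigma_\tau$ belongs to the standard family of stability conditions with central charges
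\begin{equation}\label{sw}
-(\ch_2-wr)+i(d-sr),\qquad w>s^2/2 .
\end{equation}
\item DT invariants \cite{KS,JS,Bou,BDLP}: for $\gamma\notin\Z\delta$ there are rational refined invariants $\bOm_\tau(\gamma,y)$. They are invariant under $\Gamma_1(3)$ and vanish unless $\gamma$ is the class of a semistable object. They satisfy the wall-crossing formula (B2) and the integrality property (B3) below. If the only semistable object of class $n\gamma_0$, up to even shifts, is the $n$-th power of a stable spherical object, then $\bOm_\tau(n\gamma_0,y)$ is given by \eqref{hyper}.
\end{itemize}

\subsection{BPS geometries of rank one}

We consider tuples $(M,\Gamma,Z,\bOm)$ of the following kind.
\begin{itemize}
\item $M$ is the complement of finitely many punctures in $\overline M=\PP^1$.
\item $\Gamma\to M$ is a local system of lattices with a parallel skew-symmetric integer pairing. Its kernel $\Gamma_f$, the flavor lattice, has corank two.
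\item $Z$ is a holomorphic section of $\Gamma^*\otimes\C$. For a real class $\gamma$, the form $\dd Z_\gamma$ vanishes identically if $\gamma\in\Gamma_f\otimes\R$, and nowhere otherwise. We put $A_\gamma:=-2\pi iZ_\gamma$ and call $|A_\gamma|$ the mass of $\gamma$.
\item $\bOm_p(\gamma,y)\in\Q(y)$ is given for $p\in M$ and $\gamma\in\Gamma_p\setminus\Gamma_f$. When it is non-zero, we call $\gamma$ and the ray $\R_{>0}A_\gamma(p)$ active at $p$.
\end{itemize}
Sums over charges will always exclude $\Gamma_f$. A \emph{frame} is a local flat section $\alpha$ of $\Gamma\otimes\C$ such that $Z_\alpha$ is a local coordinate. Our constructions depend only on the line spanned by $\alpha$ in $(\Gamma/\Gamma_f)\otimes\C$, and we identify frames that span the same line.

A point $p$ is \emph{generic} if any two classes whose central charges lie on a common ray have zero pairing. The non-generic points lie on countably many real curves, the walls, so generic points are dense.

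In the completed quantum torus with relations $e_\gamma e_{\gamma'}=(-y)^{\langle\gamma,\gamma'\rangle}e_{\gamma+\gamma'}$ we attach to a ray $\ell$ the element
\begin{equation}
\mathbb S_\ell(p)=\exp\Big(\sum_{A_\gamma(p)\in\ell}\frac{\bOm_p(\gamma,y)}{y-y^{-1}}\,e_\gamma\Big).
\end{equation}
For a sector $\mathcal V$ of opening less than $\pi$, we let $\mathbb S_{\mathcal V}(p)$ be the product of the $\mathbb S_\ell(p)$, $\ell\subset\mathcal V$, with arguments increasing from left to right.

\begin{dfn}\label{geom}
The tuple $(M,\Gamma,Z,\bOm)$ is a \emph{BPS geometry of rank one} if the following holds.
\begin{itemize}
\item[(B1)] Support property: active classes satisfy $|Z_\gamma(p)|\geq c\|\gamma\|$, with $c>0$ locally uniform in $p$.
\item[(B2)] Wall-crossing: if the boundary rays of $\mathcal V$ are not active at $p_0$, then each coefficient of $\mathbb S_{\mathcal V}(p)$ is constant near $p_0$.
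\item[(B3)] Integrality: at generic points
\begin{equation}
\bOm_p(\gamma,y)=\sum_{n|\gamma}\frac{y-y^{-1}}{n(y^n-y^{-n})}\,\Omega_p(\gamma/n,y^n),
\end{equation}
where $\Omega_p(\gamma,y)=\sum_n\Omega_n(\gamma)y^n\in\Z[y^{\pm1}]$ is invariant under $y\to y^{-1}$.
\item[(B4)] Large volume point: around one puncture $p_\infty$ there is a single-valued frame $\alpha_\infty$, and the smallest mass of an active class tends to infinity as $p\to p_\infty$.
\item[(B5)] Conifold points: at every other puncture there is a primitive monodromy invariant class $\gamma_0$ such that $t=Z_{\gamma_0}$ is a local coordinate vanishing at the puncture, the functions
\begin{equation}\label{log}
Z_\gamma-\frac{\langle\gamma_0,\gamma\rangle}{2\pi i}\,t\log t
\end{equation}
are holomorphic at $t=0$, and for small $t$
\begin{equation}\label{hyper}
\bOm(n\gamma_0,y)=\frac{y-y^{-1}}{n(y^n-y^{-n})},\qquad n\in\Z\setminus\{0\}.
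\end{equation}
Moreover, on each bounded range of $\arg t$ there is $c>0$ such that, for small $t$, every active class can be written as
\begin{equation}\label{unif}
\gamma=\gamma'+n\gamma_0,\qquad n\in\Z,\qquad Z_{\gamma'},\,Z_{n\gamma_0}\in\R_{\geq0}Z_\gamma,\qquad|Z_{\gamma'}|\geq c\|\gamma'\| .
\end{equation}
\end{itemize}
\end{dfn}

\begin{rem}
To compare conventions, let $m=\langle\gamma_1,\gamma_2\rangle>0$. With our ordering, (B2) says that two states of index $1$ contribute $(-1)^{m-1}(y^m-y^{-m})/(y-y^{-1})$ to $\gamma_1+\gamma_2$ on the side $\arg Z_{\gamma_1}<\arg Z_{\gamma_2}$. This is the contribution of the $\PP^{m-1}$ of extensions that are stable on that side when $\langle-,-\rangle$ is the Euler form.
\end{rem}

\subsection{The BPS geometry of local $\PP^2$}

To avoid the orbifold point we pass to $\Gamma(3)\subset\Gamma_1(3)$, which acts freely on $\HH$. The curve $M=\HH/\Gamma(3)$ is $\PP^1$ minus the four cusps $i\infty,0,1,-1$.

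\begin{prop}\label{p2geom}
The data of Section \ref{sec:p2} define a BPS geometry of rank one on $M=\HH/\Gamma(3)$.
\end{prop}

\begin{proof}
We have $\dd Z_\gamma=(d-r\tau)\dd T$ and $\dd T$ has no zeros, so the condition on $Z$ holds. It remains to check (B4) and (B5).\\

At $p_\infty=i\infty$ take $\alpha_\infty=(0,1,0)$, so that $Z_{\alpha_\infty}=T$. Let $E$ be semistable for \eqref{sw}, with $r\neq0$. We recall the standard proof of the Bogomolov inequality (compare \cite{LZ}). Move $(s,w)$ along the straight line towards $(d/r,\ch_2/r)$. The phase of $E$ and the plane of classes aligned with it do not change, so $E$ stays semistable. Its central charge vanishes at the end point, which must therefore lie outside the convex region $w>s^2/2$. Hence $(d/r)^2-2\ch_2/r=\nu^2$ with $\nu\in\R$. In a vertical strip we have $T=\tau+O(1)$ and $T_D=T^2/2+O(|\tau|)$, so
\begin{equation}
|Z_\gamma|=|r|\cdot\Big|\tfrac12\big(T-\tfrac dr-\nu\big)\big(T-\tfrac dr+\nu\big)+O(|\tau|)\Big|\geq\tfrac12(\im T)^2-O(|\tau|).
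\end{equation}
If $r=0$ and $d\neq0$, then $|Z_\gamma|\geq\im T$. This proves (B4).\\

The other three cusps are permuted by $\tau\to\tau+1$, so we consider $\tau=0$. Let $\gamma_0=[\mathcal O]$, $t=-T_D$, $\tau'=-1/(3\tau)$ and $q'=e^{2\pi i\tau'}$. The transformation law of $\eta$ gives
\begin{equation}\label{tq}
\dd t=3^{5/2}i\,\frac{\eta(3\tau')^9}{\eta(\tau')^3}\,\dd\tau',\qquad\dd T=3\tau'\,\dd t,\qquad t=\frac{3^{5/2}}{2\pi}q'+O(q'^2).
\end{equation}
Since $\langle\gamma_0,\gamma\rangle=3d$, this proves \eqref{log}.

Follow the vertical line $\re\tau'=1/2$ from the orbifold point to the cusp. By \eqref{tq}, $t$ is real and increases from $-1/3$ to $0$, while $\re T=3t/2$. Thus
\begin{equation}
Z_{E_0}=t,\qquad\re Z_{E_1}=\re Z_{E_2}=-(1+t)/2 .
\end{equation}
All three central charges stay in the left half-plane. The heart attached to this half-plane is therefore generated by $E_0,E_1,E_2$ along the whole line, and also on a small half-disc $\re t<0$. When $t$ passes into the next half-disc, the heart is replaced by its simple tilt at $E_0$. Its simple objects are a shift of $E_0$ and two objects whose classes agree with those of $E_1,E_2$ modulo $\gamma_0$. We keep the names $E_0,E_1,E_2$ for them. Taken half-open, the two half-discs form a fundamental domain for the monodromy. On both of them
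\begin{equation}\label{reZ}
\re Z_{E_0}\leq0,\qquad\re Z_{E_1},\ \re Z_{E_2}\leq-1/3 .
\end{equation}
The only object of class $n[E_0]$ in the heart is $E_0^{\oplus n}$, which gives \eqref{hyper}.

Let $E\neq E_0$ be a stable object of the heart, of class $\sum n_i[E_i]$. Since $E_0$ is stable, $\mathrm{Hom}(E_0,E)=0$ or $\mathrm{Hom}(E,E_0)=0$. By the long exact sequence, $\hom(E_0,-)-\mathrm{ext}^1(E_0,-)$ is superadditive on short exact sequences. In the first case we therefore get
\begin{equation}
0\geq n_0-n_1\,\mathrm{ext}^1(E_0,E_1)-n_2\,\mathrm{ext}^1(E_0,E_2),
\end{equation}
and the second case is dual. So $n_0\leq C(n_1+n_2)$. Given a semistable object, let $\gamma'$ be the sum of the classes of its stable factors other than $E_0$. Then \eqref{unif} follows from \eqref{reZ}.
\end{proof}

\section{The associated partition function}\label{sec:pf}

From now on we fix a BPS geometry of rank one and a number $b>0$. Define constants $c_g$ by
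\begin{equation}
\frac{1}{4\sinh(bs/2)\sinh(s/2b)}=\sum_{g\geq0}c_gs^{2g-2},\qquad c_0=1,\quad c_1=-\frac{b^2+b^{-2}}{24}.
\end{equation}
We also fix a \emph{genus one potential}. By this we mean a holomorphic function $F_1^\alpha$ for each frame $\alpha$, given up to an additive constant, such that
\begin{equation}\label{F1}
\dd F_1^\beta=\dd F_1^\alpha-\tfrac12\,\dd\log(\dd Z_\beta/\dd Z_\alpha),
\end{equation}
and such that $F_1^{\gamma_0}-c_1\log t$ is holomorphic at each conifold point.

\subsection{Quantized central charges and changes of frame}

Let $\alpha$ be a frame and $t=Z_\alpha$. For $\gamma\in\Gamma\otimes\C$ put $m=\langle\alpha,\gamma\rangle$ and
\begin{equation}
x_\gamma:=-\frac{A_\gamma}{\ep}+m\ep\,(\partial_t+\partial_tF_1^\alpha).
\end{equation}
Since $\Gamma/\Gamma_f$ has rank two, $\langle\alpha,\gamma\rangle\gamma'-\langle\alpha,\gamma'\rangle\gamma+\langle\gamma,\gamma'\rangle\alpha$ is a flavor class. It follows that
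\begin{equation}\label{heis}
[x_\gamma,x_{\gamma'}]=-2\pi i\langle\gamma,\gamma'\rangle,\qquad e^{x_\gamma}e^{x_{\gamma'}}=e^{-\pi i\langle\gamma,\gamma'\rangle}e^{x_{\gamma+\gamma'}},
\end{equation}
where the exponential is the difference operator
\begin{equation}\label{shift}
(e^{x_\gamma}f)(t)=\exp\Big(-\frac1\ep\int_0^1A_\gamma(t+sm\ep)\,\dd s+F_1^\alpha(t+m\ep)-F_1^\alpha(t)\Big)f(t+m\ep).
\end{equation}

Let $\mathcal D=\bigoplus_{\gamma\in\Gamma\otimes\R}\mathcal D_\gamma$ be the abstract algebra defined by \eqref{heis}, in which $\mathcal D_\gamma$ consists of the polynomials in the $x$'s multiplied by $e^{x_\gamma}$. Equivalently, $\mathcal D$ is the algebra of finitely supported distributions on $\Gamma\otimes\R$ under twisted convolution, with $e^{x_\gamma}$ the delta function at $\gamma$. It acts in every frame. For $P\in\mathcal D_\gamma$, the operator $e^{A_\gamma/\ep}P$ is a convergent Laurent series in $\ep$ whose coefficients are differential operators.\\

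Now let $\beta$ be a second frame, with $m=\langle\alpha,\beta\rangle\neq0$. For $p'$ near $p$ define a coordinate $w$ and a function $J$ by
\begin{equation}\label{morse}
-\frac{w^2}{2}=\frac{2\pi i}{m}\int_p^{p'}\big(Z_\beta-Z_\beta(p)\big)\,\dd Z_\alpha,\qquad J=e^{F_1^\alpha(p')-F_1^\alpha(p)}\frac{\partial_wZ_\alpha}{\partial_wZ_\alpha|_{w=0}} .
\end{equation}
The \emph{change of frame} is the formal Gaussian integral
\begin{equation}\label{T}
(\TT_{\beta\alpha}f)(p):=\sum_{k\geq0}\frac{\ep^{2k}}{2^kk!}\,\partial_w^{2k}(Jf)\big|_{w=0}.
\end{equation}
We put $\TT_{\alpha\alpha}=1$. Expanded in Feynman graphs, \eqref{T} is the transformation rule of \cite{ABK,CI}, which is the holomorphic form of the anomaly equations. We write $H^\infty(V)$ for the Banach space of bounded holomorphic functions on $V$.

\begin{lem}\label{frame}
For $V\Subset V'$, the coefficient of $\ep^{2k}$ in $\TT_{\beta\alpha}$ has norm at most $C^{k+1}k!$ as a map $H^\infty(V')\to H^\infty(V)$. Moreover $\TT_{\beta\alpha}\,x_\gamma=x_\gamma\,\TT_{\beta\alpha}$ and $\TT_{\beta'\beta}\TT_{\beta\alpha}=\TT_{\beta'\alpha}$.
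\end{lem}

\begin{proof}
The bound is Cauchy's estimate. Write $t=Z_\alpha$ and $s=Z_\beta$. By \eqref{F1}, the function $e^{F_1^\beta}\TT_{\beta\alpha}f$ is a constant multiple of the formal integral $\int e^{-w^2/2\ep^2}e^{F_1^\alpha}f\,\dd t(p')$. Integration by parts turns $2\pi is/\ep+m\ep\partial_t$ into multiplication by $2\pi is(p)/\ep$. Applying $2\pi it(p)/\ep-m\ep\,\partial/\partial s(p)$ to the integral inserts the factor $2\pi it(p')/\ep$. So $\TT_{\beta\alpha}$ intertwines $x_\beta$ and $x_\alpha$, and hence every $x_\gamma$.

The operator $\TT_{\beta'\alpha}^{-1}\TT_{\beta'\beta}\TT_{\beta\alpha}$ now commutes with $x_\alpha$ and $x_\beta$, so it is a constant series. Changing $F_1^\alpha$ only conjugates it, so we may compute it with $F_1^\alpha=0$. Each of its coefficients is then a universal rational function of finitely many derivatives of $s(t)$. Its total derivative vanishes for every germ $s(t)$, so it does not depend on these derivatives at all. When $s(t)$ is linear, all three operators fix the function $1$. Hence the constant is $1$.
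\end{proof}

\subsection{The conifold series and the Faddeev quantum dilogarithm}

For $\re a>0$ define $\Upsilon(a)$ by
\begin{equation}\label{ups}
\log\Upsilon(a):=-\int_0^\infty e^{-as}\Big(\frac{1}{4\sinh(bs/2)\sinh(s/2b)}-\frac1{s^2}-c_1\Big)\frac{\dd s}{s}.
\end{equation}
Rotating the contour extends it to $|\arg a|<\pi$. By Watson's lemma, on closed subsectors it is asymptotic to the even series
\begin{equation}
\log\widehat\Upsilon(a):=-\sum_{g\geq2}(2g-3)!\,c_g\,a^{2-2g}.
\end{equation}
For $b=1$ the coefficients are $B_{2g}/(2g(2g-2))$. We need two classical properties of $\Upsilon$.

First, the integral representation of the Barnes double Gamma function \cite{Ru} gives
\begin{equation}\label{G}
G(a):=\Upsilon(a)\exp\Big(\big(\tfrac12a^2+c_1\big)\log a-\tfrac34a^2\Big)=\Gamma_2\big(a+\tfrac12(b+b^{-1})\,\big|\,b,b^{-1}\big)^{-1}.
\end{equation}
So $G$ is entire, and all its zeros are negative real numbers.

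Second, for $\im a>0$ put $\kk(a):=\Upsilon(-a)/\Upsilon(a)$. After the substitution $s\to-s$ in $\log\Upsilon(-a)$, the two contours lie on either side of the poles at $s=-2\pi iu$, $u>0$. Therefore
\begin{equation}\label{refl}
\log\kk(a)=\frac{\pi i}{2}\sum_{0<u<u_0}\operatorname{Res}_u\frac{e^{2\pi iau}\,\dd u}{u\sin(\pi bu)\sin(\pi u/b)}+O(e^{-2\pi u_0\im a})
\end{equation}
as $a\to\infty$ in closed subsectors of the upper half-plane, for every $u_0$ that is not a pole. If $b^2\in\Q$ the sines are periodic in $u$, and the full residue series converges to $\log\kk$. For all $b$, the same contour integral gives
\begin{equation}\label{func}
\kk(a+b^{\pm1}/2)=\big(1+e^{2\pi ib^{\pm1}a}\big)\,\kk(a-b^{\pm1}/2),
\end{equation}
and the exponential of the residue series satisfies \eqref{func} formally. In the usual notation for the Faddeev quantum dilogarithm, $\kk(a)=\Phi_b(ia)^{-1}$.

\subsection{The partition function of local $\PP^2$}

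\begin{prop}\label{formal}
There is a unique collection of series
\begin{equation}
f^\alpha=\exp F^\alpha,\qquad F^\alpha=\sum_{g\geq2}F_g^\alpha\,(2\pi\ep)^{2g-2},
\end{equation}
one for each frame, with holomorphic coefficients and the following properties:
\begin{itemize}
\item $f^\beta=\TT_{\beta\alpha}f^\alpha$.
\item Gap condition: the coefficients of $f^{\gamma_0}/\widehat\Upsilon(t/\ep)$ are holomorphic at each conifold point.
\item The functions $F_g^{\alpha_\infty}$ extend holomorphically to $p_\infty$ and vanish there.
\end{itemize}
We call $f$ the partition function and $F$ the free energy.
\end{prop}

\begin{proof}
Cover $\overline M$ by discs, each with a frame, using $\gamma_0$ and $\alpha_\infty$ at the punctures. The unknown on a disc is $f^\alpha$, or $f^{\gamma_0}/\widehat\Upsilon$ at a conifold point. By Lemma \ref{frame} the transition operators form a cocycle, and they are $1+O(\ep^2)$. Given a solution modulo $\ep^{2k}$, the obstruction at the next order lies in $H^1(\PP^1,\mathcal O)=0$. The ambiguity lies in $H^0(\PP^1,\mathcal O)=\C$, and is fixed by the value at $p_\infty$.
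\end{proof}

For local $\PP^2$ the refined genus one potential \cite{ABK,HK} is
\begin{equation}
F_1^{\alpha_\infty}=-\frac12\log\big(\eta(\tau)\eta(3\tau)\big)-\frac{(b-b^{-1})^2}{2}\log\frac{\eta(\tau)}{\eta(3\tau)} .
\end{equation}
It satisfies \eqref{F1} under monodromy because the two eta expressions have weights $1$ and $0$. In the variable $\tau'$ of \eqref{tq} one finds $F_1^{\gamma_0}=c_1\log q'+\text{holomorphic}$, as required. The series of Proposition \ref{formal} is then the refined B-model free energy of \cite{KW,HK,AMP}, without its constant term at large volume.

\begin{prop}\label{isgw}
For local $\PP^2$ and $b=1$ one has $F_g^{\alpha_\infty}=\sum_{d>0}N_{g,d}\,Q^d$, where $N_{g,d}$ are the GW invariants and $Q=-e^{2\pi iT}$.
\end{prop}

\begin{proof}
By \cite[Theorems A and B]{CI}, the GW potentials extend to a global section of the Fock sheaf. That is, they define holomorphic potentials in all frames on $M$, related by the Feynman rule of \cite{ABK}. The genus zero potential of \cite{CI} satisfies $\partial_T^3F_0/\lambda^2=(2\pi i/3\ep^2)\,\partial_T\tau$ for $\lambda=2\pi\ep$. This is the third derivative of the exponent $-w^2/2\ep^2$ in \eqref{morse}, so their rule is \eqref{T} in our normalization. Dropping the constant maps multiplies $f$ by a constant series and gives the condition at $p_\infty$.

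Brini \cite{Bri} proves that the potential in the conifold frame is
\begin{equation}
\frac{3^{g-1}B_{2g}}{2g(2g-2)}\,t_{\mathrm{CF}}^{2-2g}+O(1),
\end{equation}
where $t_{\mathrm{CF}}=27q'+O(q'^2)$ is the vanishing period; another proof is given in \cite{CGYZ}. By \eqref{tq} we have $t_{\mathrm{CF}}=2\pi\sqrt3\,t$, so this is our gap condition. The claim follows from uniqueness.
\end{proof}

\subsection{The wall-crossing operators}

Put $y_\pm=-e^{-\pi ib^{\pm2}}$. By \eqref{heis}, the assignments $e_\gamma\mapsto e^{b^{\pm1}x_\gamma}$, $y\mapsto y_\pm$ are two commuting representations of the quantum torus. If $b^2\notin\Q$, then $y_\pm$ are not roots of unity, so by (B2) and (B3) they are not poles of $\bOm$. In this case we define
\begin{equation}\label{S}
S_\ell(p):=\exp\Big(\sum_\pm\sum_{A_\gamma(p)\in\ell}\frac{\bOm_p(\gamma,y_\pm)}{y_\pm-y_\pm^{-1}}\,e^{b^{\pm1}x_\gamma}\Big),
\end{equation}
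and let $S_{\mathcal V}(p)$ be the ordered product over a sector. We call $b^{\pm1}\gamma$ an \emph{active degree} if $\gamma$ is an active class. By (B1), $S_{\mathcal V}(p)$ is a formal sum of homogeneous elements of $\mathcal D$, only finitely many of which have mass below a given bound.

\begin{lem}\label{ops}
The operators $S_\ell(p)$ extend by continuity to all $b>0$, and $\log S_\ell(p)$ is supported in active degrees. The products $S_{\mathcal V}(p)$ satisfy (B2). At generic points
\begin{equation}\label{Sgen}
S_\ell(p)=\prod_{A_\gamma(p)\in\ell}\ \prod_n\Phi_b\Big(\frac{x_\gamma}{2\pi}+\frac{in}{2}(b-b^{-1})\Big)^{-\Omega_n(\gamma)},
\end{equation}
where each factor is expanded by means of the residue series \eqref{refl}. For $b=1$ and every $p$,
\begin{equation}\label{S1}
\log S_\ell(p)=\sum_{A_\gamma(p)\in\ell}\bOm_p(\gamma,1)\,D_\gamma,\qquad D_\gamma:=\frac{1}{2\pi i}(1-x_\gamma)e^{x_\gamma}.
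\end{equation}
\end{lem}

\begin{proof}
For $b^2\notin\Q$, property (B2) is inherited from the quantum torus. If $p$ is also generic, then (B3) gives
\begin{equation}\label{res}
\log S_\ell(p)=\frac{\pi i}{2}\sum_{A_\gamma(p)\in\ell}\ \sum_{u>0}\operatorname{Res}_u\frac{\Omega_p\big(\gamma,e^{\pi iu(b-b^{-1})}\big)\,e^{ux_\gamma}\,\dd u}{u\sin(\pi bu)\sin(\pi u/b)},
\end{equation}
as one checks at the simple poles $u=nb^{\pm1}$. This is \eqref{Sgen}. A partial sum of \eqref{res} is a contour integral, so as a distribution on $\Gamma\otimes\R$ it depends continuously on $b$, also when poles collide. This defines $S_\ell(p)$ for generic $p$ and all $b$.

For arbitrary $p$ and in bounded mass, (B2) expresses $S_\ell(p)$ as a finite product of such factors at a nearby generic point. So the limit exists here as well, and (B2) passes to the limit.

For $b=1$ the double pole at $u=n$ contributes $\Omega_p(\gamma,1)D_{n\gamma}/n^2$, which proves \eqref{S1} at generic points. From \eqref{heis} one computes $[D_\gamma,D_{\gamma'}]=(-1)^{\langle\gamma,\gamma'\rangle}\langle\gamma,\gamma'\rangle D_{\gamma+\gamma'}$. This is the limit as $y\to1$ of the commutation relation of the elements $e_\gamma/(y-y^{-1})$. The general case of \eqref{S1} now follows from the Baker-Campbell-Hausdorff formula.
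\end{proof}

\begin{rem}
For $b=1$ and generic $p$, conjugation by $S_\ell$ sends $e^{x_\beta}$ to
\[
e^{x_\beta}\prod_{A_\gamma\in\ell}(1-e^{x_\gamma})^{\Omega(\gamma,1)\langle\beta,\gamma\rangle}.
\]
These are the jumps of the twistor coordinates in \cite{GMN,BrRH,AST}. The problem solved in the next section is thus a linear counterpart of the Riemann-Hilbert problem considered there.
\end{rem}

Near a conifold point we write $a=t/\ep$, so that $x_{\gamma_0}=2\pi ia$ in the frame $\gamma_0$. By \eqref{hyper}, the positive multiples of $\gamma_0$ contribute the factor $K=\Phi_b(ia)^{-1}$, which is the formal expansion of $\kk(a)$.

\section{A Riemann-Hilbert problem for the partition function}\label{sec:rh}

In this section we fix $L>0$ and construct functions with the jumps $S_\ell$, up to errors $O(e^{-L/|\ep|})$. For a wall-crossing operator $S$ at $p$, we write $S^L$ for the finite sum of its components of mass at most $2L$.

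\subsection{Operators on a sector}\label{sec:operators}

Fix a direction $\vartheta$, and let $\ep$ range over
\begin{equation}
\Sigma_\vartheta=\{|\arg\ep-\vartheta|<\pi/10,\ 0<|\ep|<\ep_0\},
\end{equation}
where $\ep_0$ may be decreased whenever necessary.

An \emph{operator} $R$ on an open set $W\subset\overline M$ consists of a bounded map $H^\infty(V')\to H^\infty(V)$ for every pair $V\Subset V'\Subset W$. These maps should be holomorphic in $\ep$ and of norm $O(e^{C/|\ep|})$, and the maps for different pairs should be compatible with restriction up to $O(e^{-c/|\ep|^2})$. The constants, including $\ep_0$, may depend on the pairs. Operators can be composed, up to errors $O(e^{-c/|\ep|^2})$, by choosing an intermediate open set. We write $R\equiv R'$ if all the maps $R-R'$ have norm $O(e^{-L/|\ep|})$. By compactness this is a local condition on $W$. We use the same symbol for functions.

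Elements of $\mathcal D$ define operators. Since $\frac32\cos\frac\pi5>1$, we have
\begin{equation}\label{heavy}
P\equiv0\ \text{ near }p\qquad\text{if}\quad P\in\mathcal D_\gamma,\quad|A_\gamma(p)|\geq\tfrac32L,\quad|\arg A_\gamma(p)-\vartheta|\leq\tfrac\pi{10}.
\end{equation}

By Lemma \ref{frame}, $\TT_{\beta\alpha}$ is a Gevrey series of order one in $\ep^2$. A truncated Laplace transform in $\ep^2$ therefore turns it into an operator with this Gevrey asymptotic expansion, which we denote by the same symbol. Gevrey expansions are compatible with products, and a function whose Gevrey expansion in $\ep^2$ vanishes is $O(e^{-c/|\ep|^2})$ \cite{LR}. So the choice of truncation is immaterial, and the identities of Lemma \ref{frame} hold up to such errors. The formula
\begin{equation}
\TT e^{x_\gamma}-e^{x_\gamma}\TT=\int_0^1e^{(1-s)x_\gamma}(\TT x_\gamma-x_\gamma\TT)\,e^{sx_\gamma}\,\dd s
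\end{equation}
extends the intertwining property to exponentials, because these have norm $O(e^{C/|\ep|})$. Hence
\begin{equation}\label{inter}
\TT_{\beta\alpha}P\equiv P\,\TT_{\beta\alpha}\quad(P\in\mathcal D),\qquad\TT_{\beta'\beta}\TT_{\beta\alpha}\equiv\TT_{\beta'\alpha}.
\end{equation}

\subsection{Charts and transition operators}

Near a conifold point let $\overline A_\gamma$ denote the limit of $A_\gamma$ at the puncture. Call an active degree \emph{heavy} if it is not a multiple of $\gamma_0$. By \eqref{log} and \eqref{unif}, heavy active degrees satisfy, uniformly as $t\to0$,
\begin{equation}\label{limit}
\overline A_\gamma\neq0,\qquad\arg A_\gamma=\arg\overline A_\gamma+o(1),\qquad|A_\gamma|\geq(1-o(1))|\overline A_\gamma|.
\end{equation}
Moreover their values $\overline A_\gamma$ form a set with finitely many points in each disc.

\begin{dfn}\label{chart}
A \emph{chart} centered at $p_0\in\overline M$ is a triple $(U,\alpha,\theta)$ with the following properties.
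\begin{itemize}
\item $U$ is a disc around $p_0$ with $U\setminus\{p_0\}\subset M$, and $\alpha$ is a frame on $U\cap M$. If $p_0$ is a puncture, $\alpha$ is $\gamma_0$ or $\alpha_\infty$.
\item $|\theta-\vartheta|<\pi/10$. If $p_0\neq p_\infty$, the ray $\R_{>0}e^{i\theta}$ contains none of the numbers $A_\gamma(p_0)$, $\gamma\in\Gamma$.
\item For $p\in U\cap M$, the arguments of the $A_\gamma(p)$ with $\gamma$ an active degree of mass at most $3L$ stay a fixed distance away from $\theta$. If $p_0$ is a conifold point, this is required only for heavy degrees.
\end{itemize}
The \emph{prefactor} of the chart is $N=1$ unless $p_0$ is a conifold point. In that case $N=\Upsilon(a)$ where $\arg A_{\gamma_0}\in(\theta-\pi,\theta]$, and $N=\Upsilon(-a)$ elsewhere.
\end{dfn}

The second condition excludes countably many $\theta$. Once it holds, so does the third for small $U$, by (B1), (B4) or \eqref{limit}. Hence there are charts at every point, with directions in any prescribed subinterval. Since $a=iA_{\gamma_0}/2\pi\ep$, the function $\Upsilon$ in a prefactor is only evaluated at points whose argument is less than $3\pi/4$ in absolute value.

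Let $S_{\theta_1\theta_2}(p)$ be the operator of the sector of directions $(\theta_1,\theta_2]$ if $\theta_1\leq\theta_2$, and the inverse of $S_{\theta_2\theta_1}(p)$ otherwise. For two charts and $p\in U_1\cap U_2\cap M$ we put
\begin{equation}\label{R}
R_{12}(p):=N_1^{-1}\,\TT_{\alpha_1\alpha_2}\,S^L_{\theta_1\theta_2}(p)\,N_2 .
\end{equation}
Here $N_i$ is the expression valid at $p$, so that $R_{12}(p)$ is an operator on a neighborhood of $p$.

\begin{prop}\label{trans}
The transition operators have the following properties.
\begin{itemize}
\item[(a)] For all $p'$ close to $p$ one has $R_{12}(p')\equiv R_{12}(p)$ near $p'$.
\item[(b)] $R_{12}R_{23}\equiv R_{13}$.
\item[(c)] $R_{12}$ is asymptotic to the formal transition operator in the proof of Proposition \ref{formal}. In particular $R_{12}=1+O(\ep^2)$.
\end{itemize}
\end{prop}

\begin{proof}
In a sector of opening less than $\pi/2$ one has $|z+z'|\geq|z|$. So the components of mass greater than a given bound form an ideal. By \eqref{heavy}, truncation at any mass between $\frac32L$ and $3L$ gives equivalent operators and is compatible with products. Now (b) follows from \eqref{inter} and $S_{\theta_1\theta_2}S_{\theta_2\theta_3}=S_{\theta_1\theta_3}$. For (c), note that $S^L-1$ is exponentially small and that both $\Upsilon(\pm a)$ are asymptotic to $\widehat\Upsilon(a)$.

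For (a), choose directions $\theta_i^+$ slightly larger than $\theta_i$ that are not active at $p$, and write
\begin{equation}\label{split}
S_{\theta_1\theta_2}(p')=S_{\theta_1\theta_1^+}(p')\;S_{\theta_1^+\theta_2^+}(p')\;S_{\theta_2\theta_2^+}(p')^{-1}.
\end{equation}
In bounded mass the middle factor is independent of $p'$ near $p$, by (B1) and (B2). By Definition \ref{chart}, $S_{\theta_i\theta_i^+}(p')$ is $1$ up to mass $3L$, with one exception: in a conifold chart it is the expansion of $\kk(\pm a)$ when $\arg A_{\pm\gamma_0}(p')\in(\theta_i,\theta_i^+]$. Let $N_i^+$ be the prefactor for the direction $\theta_i^+$. In all cases, the definition of $\kk$ and \eqref{refl} give
\begin{equation}
N_i\equiv S^L_{\theta_i\theta_i^+}(p')\,N_i^+ .
\end{equation}
Thus $R_{12}(p')\equiv(N_1^+)^{-1}\TT_{\alpha_1\alpha_2}S^L_{\theta_1^+\theta_2^+}(p)N_2^+$. The right hand side is a single expression near $p$, since $\theta_i^+$ is not active at $p$.
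\end{proof}

The next result says that the gap condition is preserved by the wall-crossing operators, even though heavy states are not local with respect to $\gamma_0$.

\begin{prop}\label{con}
Suppose that two charts are centered at the same puncture. Then there is an operator $R_{12}$ on a full neighborhood of the puncture that is equivalent to $R_{12}(p)$ near every other point $p$ of this neighborhood. Properties (b) and (c) of Proposition \ref{trans} hold at the puncture as well.
\end{prop}

\begin{proof}
At $p_\infty$ we can take $R_{12}=1$, by (B4). Consider a conifold point and assume $\theta_1<\theta_2$; the opposite order is treated in the same way, with inverses. By \eqref{limit} we may shrink the disc so that the heavy active degrees with $|\overline A_\gamma|\leq2L$ stay away from the directions $\theta_1,\theta_2$. Let $B(p)$ be the sum of the components of $S_{\theta_1\theta_2}(p)$ with $|\overline A_\gamma|\leq2L$. The discarded components again form an ideal, but now all powers of $e^{x_{\gamma_0}}$ are kept.

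Let $\psi=\arg A_{\gamma_0}$ run through $(\theta_2-\pi,\theta_1+\pi)$, and trivialize $\Gamma$ on this range. In the present truncation the operators $S_{\theta_i\theta_i^+}$ in \eqref{split} are exactly $1$ or $K$. So $B(p)$ takes constant values $B_+$, $B_0$, $B_-$ on the three ranges $\psi\leq\theta_1$, $\theta_1<\psi\leq\theta_2$, $\psi>\theta_2$, and
\begin{equation}\label{KB}
B_0=KB_+=B_-K .
\end{equation}
In the first and third range, no active degree in the sector is aligned with $\pm\gamma_0$. Hence $n=0$ in \eqref{unif}, and $B_\pm$ are finite sums. Put
\begin{equation}
R^\pm:=\Upsilon(\pm a)^{-1}B_\pm\,\Upsilon(\pm a).
\end{equation}
For fixed $\ep$, each of these is a finite linear combination, with functions of $t$ as coefficients, of derivatives $\partial_a^j$ composed with shifts $a\to a+\mu$, $\mu\in b\Z+b^{-1}\Z$.

We claim that $R^+=R^-$ for $\im a>0$. Conjugation by $K$ multiplies a shift by $K(a)/K(a+\mu)$. By \eqref{func}, this is the convergent expansion of $\kk(a)/\kk(a+\mu)$. Conjugation also replaces $\partial_a$ by $\partial_a-\partial_a\log K$. Derivatives occur only when $b^2\in\Q$, and then the series $\log K$ converges to $\log\kk$. So the formal identity $KB_+K^{-1}=B_-$ can be summed, and gives $\kk B_+\kk^{-1}=B_-$. This is the claim.

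Next we locate the singularities of the coefficients. Put $m=\langle\gamma_0,\gamma\rangle$. By \eqref{log} and the condition on $F_1^{\gamma_0}$,
\begin{equation}
x_\gamma=m\Big(\partial_a+a\log a+\frac{c_1}{a}\Big)+(\text{a function holomorphic at }t=0).
\end{equation}
Comparing with \eqref{G}, we find functions $h^\pm_\gamma$, holomorphic on the disc, such that
\begin{equation}
\Upsilon(\pm a)^{-1}x_\gamma\Upsilon(\pm a)=G(\pm a)^{-1}\,(m\partial_a+h_\gamma^\pm)\,G(\pm a).
\end{equation}
Therefore the coefficients of $R^\pm$ are meromorphic on a slightly smaller disc, with poles only at zeros of $G(\pm a)$. The poles of $R^+$ lie on $a<0$ and those of $R^-$ on $a>0$. As the two operators coincide, there are no poles at all. We define $R_{12}:=R^+=R^-$.

By \eqref{limit}, the components in which $B(p)$ and $S^L_{\theta_1\theta_2}(p)$ differ have mass at least $\frac32L$. So \eqref{heavy}, \eqref{refl} and \eqref{KB} show that $R_{12}\equiv R_{12}(p)$ on all three ranges. The same argument with $-\gamma_0$ in place of $\gamma_0$ covers $\psi\in(\theta_2,\theta_1+2\pi)$. It produces the same operator, since both constructions give $R^-$ on the common range.

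Finally, $R_{12}$ maps holomorphic functions on a disc to holomorphic functions on a smaller disc. By the maximum principle, every estimate that holds on small circles around $t=0$ holds inside them. This gives the required norm bounds, as well as (b) and (c).
\end{proof}

\subsection{The sectorial partition functions}

\begin{prop}\label{sect}
Let $p\in M$, let $\alpha$ be a frame at $p$, and let $L>0$. There are rays $\ell_j$ with directions $\theta_0<\dots<\theta_n=\theta_0+2\pi$, containing every $A_\gamma(p)$ with $\gamma$ an active degree of mass at most $2L$, and functions $f_j$, $j\in\Z/n$, with the following properties.
\begin{itemize}
\item $f_j$ is holomorphic on the product of a neighborhood of $p$ with an open sector of small radius containing the directions $\theta_j\leq\arg\ep\leq\theta_{j+1}$.
\item $f_j$ is uniformly asymptotic to $f^\alpha$.
\item On the overlap of consecutive sectors, uniformly near $p$,
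\begin{equation}\label{jump}
f_{j-1}=S^L_{\ell_j}(p)\,f_j+O(e^{-L/|\ep|}).
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
First fix $\vartheta$ and cover $\overline M$ by finitely many charts. Refine this cover to a finite cover by small discs $U_i$, each assigned to a chart containing its closure, with $p_\infty\in U_0$. By Propositions \ref{trans} and \ref{con} and a Lebesgue number argument, we may assume that each transition operator $R_{ij}$ is given by a single expression near $\overline U_i\cap\overline U_j$. Lemma \ref{cousin}(b) of the appendix then provides bounded holomorphic functions $h_i$ on $U_i\times\Sigma_\vartheta$ with $h_0(p_\infty,\ep)=1$ and $h_i\equiv R_{ij}h_j$ on $U_i\cap V_j$. Here the $V_j\Subset U_j$ still cover $\overline M$.

For an arbitrary chart $\mathsf c$ we define $h_{\mathsf c}:=R_{\mathsf ci}h_i$ near any of its points that lies in $V_i$. By the cocycle property, $h_{\mathsf c}$ is well defined up to $\equiv$, and $h_{\mathsf c}\equiv R_{\mathsf{cc}'}h_{\mathsf c'}$ for all pairs of charts. We call this collection the solution for $\vartheta$.

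We apply the estimate of Lemma \ref{cousin}(a) twice. First, truncate the formal solution of Proposition \ref{formal} at order $\ep^k$. By Proposition \ref{trans}(c) it satisfies the gluing equations up to $O(\ep^{k+1})$, and it has the value $1$ at $p_\infty$. So it differs from $(h_i)$ by $O(\ep^{k+1})$. Thus in a chart centered in $M$ with frame $\alpha$, the solution is asymptotic to $f^\alpha$.

Second, let $|\vartheta-\vartheta'|<\pi/10$. Cover $\overline M$ by triples that are charts for both directions, and refine the cover so that both solutions are given by single functions on each disc. Their difference vanishes at $p_\infty$ and satisfies the gluing equations, both up to $O(e^{-L/|\ep|})$. Hence the two solutions are equivalent on $\Sigma_\vartheta\cap\Sigma_{\vartheta'}$.

Now choose the $\theta_j$ with gaps smaller than $\pi/20$, and choose $\vartheta_j\in(\theta_j,\theta_{j+1})$ such that no $A_\gamma(p)$, $\gamma\in\Gamma$, lies on the corresponding ray. Let $f_j$ be the solution for $\vartheta_j$ in a chart $(U,\alpha,\vartheta_j)$ centered at $p$. The transition operator between consecutive charts is $S^L_{\vartheta_{j-1}\vartheta_j}(p)=S^L_{\ell_j}(p)$, which gives \eqref{jump}.
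\end{proof}

\section{Resurgence and Donaldson-Thomas invariants}\label{sec:res}

\subsection{Review of alien derivatives}

We follow the conventions of \cite{MS}. The Borel transform of $\varphi=\sum_kv_k\ep^k\in\C((\ep))$ is $\widehat\varphi(\xi)=\sum_{k\geq1}v_k\xi^{k-1}/(k-1)!$. If it converges, $\varphi$ is encoded by the singular germ
\begin{equation}
\operatorname{sing}\varphi\,(\xi)=\frac{1}{2\pi i}\Big(\sum_{k\geq0}\frac{(-1)^kk!\,v_{-k}}{\xi^{k+1}}+\widehat\varphi(\xi)\log\xi\Big),
\end{equation}
taken modulo holomorphic germs. The series $\varphi$ is \emph{resurgent} if $\widehat\varphi$ converges and, for every $L$, continues along all paths of length less than $L$ that start at $0$ and afterwards avoid some finite set depending on $L$.

For $\omega\in\C^\times$, continue $\widehat\varphi$ along the segment from $0$ to $\omega$, passing to the right of the intermediate singular points. If the result equals $\operatorname{sing}\psi\,(\xi-\omega)$ up to a germ holomorphic at $\omega$, one writes $\Delta^+_\omega\varphi=\psi$. The Stokes automorphism of a ray $\ell$ and \'Ecalle's alien derivatives $\Delta_\omega$ are defined by
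\begin{equation}
\mathfrak S_\ell=1+\sum_{\omega\in\ell}e^{-\omega/\ep}\Delta_\omega^+=\exp\Big(\sum_{\omega\in\ell}e^{-\omega/\ep}\Delta_\omega\Big).
\end{equation}

\subsection{The Stokes automorphisms of the partition function}

Let $\mathcal A_L(p)$ be the set of sums $\sum_iA_{\gamma_i}(p)$, including the empty sum, where the $\gamma_i$ are active degrees with $\sum_i|A_{\gamma_i}(p)|<L$. It is finite by (B1).

\begin{thm}\label{main}
Consider a BPS geometry of rank one with a genus one potential, for example local $\PP^2$ with any $b>0$. Let $p\in M$, let $\alpha$ be a frame at $p$, and write $f=f^\alpha$, $F=F^\alpha$. Then $f(p)$ and $F(p)$ are resurgent, and for paths of length less than $L$ it suffices to avoid $\mathcal A_L(p)$. For every ray $\ell$ the following identities hold at $p$:
\begin{equation}\label{stokes}
\mathfrak S_\ell f=S_\ell(p)f,\qquad\sum_{\omega\in\ell}e^{-\omega/\ep}\Delta_\omega F=\frac{(\log S_\ell(p))f}{f}.
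\end{equation}
\end{thm}

\begin{proof}
\emph{Step 1: a family of series closed under the jumps.} For $P\in\mathcal D_\gamma$ introduce a symbol $[P]$, standing for $(e^{A_\gamma/\ep}Pf)(p)$. An \emph{expression} $\varphi$ is a polynomial in such symbols, in $1/[1]$ and in $\log[1]$. It defines a series in $\C((\ep))$, which we also denote by $\varphi$. Substituting $S_\ell(p)f$ for $f$ and expanding gives
\begin{equation}\label{subst}
\varphi\longmapsto\varphi+\sum_{\omega\in\ell}e^{-\omega/\ep}\varphi^\omega .
\end{equation}
Here each $\varphi^\omega$ is an expression, and $\omega$ runs over the sums of those $A_\gamma(p)\in\ell$ for which $\gamma$ is an active degree.

Fix $L$. Replacing $f$ by the function $f_j$ of Proposition \ref{sect} gives a function $\varphi_j(\ep)$ asymptotic to $\varphi$. By \eqref{jump}, on the ray $\ell_j$ we have, for some $k$,
\begin{equation}\label{phijump}
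\varphi_{j-1}-\varphi_j=\sum_{\omega\in\ell_j,\ |\omega|<L}e^{-\omega/\ep}\varphi_j^\omega+O(|\ep|^{-k}e^{-L/|\ep|}).
\end{equation}
The differences are exponentially small on the overlaps. By the Ramis-Sibuya theorem \cite{LR}, the asymptotic expansions are therefore Gevrey of order one, and $\widehat\varphi$ converges.\\

\emph{Step 2: an integral representation.} For $\theta\in[\theta_j,\theta_{j+1}]$ and small $\rho>0$ put
\begin{equation}
I_{j,\theta}[\varphi](\xi):=-\frac{1}{2\pi i}\int_0^{\rho e^{i\theta}}e^{\xi/\ep}\varphi_j(\ep)\frac{\dd\ep}{\ep^2},\qquad\re(\xi e^{-i\theta})<0 .
\end{equation}
Changing $\rho$ adds an entire function. By the Gevrey property, $\varphi_j$ is the sum of $\sum_{k\leq0}v_k\ep^k$, a truncated Laplace transform of $\widehat\varphi$, and an exponentially small function. Inserting this gives
\begin{equation}\label{major}
I_{j,\theta}[\varphi]=\operatorname{sing}\varphi+(\text{holomorphic})\qquad\text{near }\xi=0 .
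\end{equation}

Cauchy's theorem on the sectors between consecutive rays $\ell_j$ gives
\begin{equation}\label{CH}
v_k=\frac{1}{2\pi i}\sum_j\Big(\int_{\rho e^{i\theta_j}}^{\rho e^{i\theta_{j+1}}}\varphi_j\frac{\dd\ep}{\ep^{k+1}}-\int_0^{\rho e^{i\theta_j}}(\varphi_{j-1}-\varphi_j)\frac{\dd\ep}{\ep^{k+1}}\Big).
\end{equation}
Multiplying by $\xi^{k-1}/(k-1)!$, summing over $k\geq1$ and using \eqref{phijump}, we obtain
\begin{equation}\label{rep}
\widehat\varphi(\xi)=\sum_j\ \sum_{\omega\in\ell_j,\ |\omega|<L}I_{j,\theta_j}[\varphi^\omega](\xi-\omega)+(\text{holomorphic for }|\xi|<L).
\end{equation}

\emph{Step 3: analytic continuation.} A \emph{term} is a function $I_{j,\theta}[\psi](\xi-\omega)$, with $\psi$ an expression, together with a way of writing its center $\omega$ as a sum of numbers $A_\gamma(p)$ over active degrees. Its \emph{weight} $\mu$ is the total mass of these degrees. Its \emph{height} at $\xi$ is $h(\xi)=\re((\omega-\xi)e^{-i\theta})$. The term is holomorphic where $h>0$.

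Suppose that $h(\xi_0)>0$, and rotate $\theta$ towards $\arg(\omega-\xi_0)$. The height at $\xi_0$ increases during the rotation, and ends at $|\omega-\xi_0|$. While $\theta$ stays in one sector, the term changes only by an entire function. When $\theta$ crosses a ray $\ell_j$, formula \eqref{phijump} produces two kinds of corrections:
\begin{itemize}
\item finitely many new terms with centers $\omega+\omega'$, $\omega'\in\ell_j$, whose weight and height both exceed the current ones by $|\omega'|$;
\item a function holomorphic where $h>-L$, in particular for $|\xi-\xi_0|<L$.
\end{itemize}

Let $\xi(s)$ be a path of length less than $L$, parametrized by arc length, that starts at $0$ and afterwards avoids $\mathcal A_L(p)$. We claim that for each $s$ the continuation of $\widehat\varphi$ exists and is the sum of
\begin{itemize}
\item finitely many terms with $h(\xi(s))>0$ and $h(\xi(s))\geq\mu-s$, and
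\item a remainder that is holomorphic for $|\xi-\xi(s)|<L-s$.
\end{itemize}
By \eqref{rep} this holds on some interval $[0,s_0]$ with $s_0>0$. For $s\geq s_0$ the path has distance at least some $d_0>0$ from $\mathcal A_L(p)$.

Assume the claim at $s\geq s_0$. A term of weight $\mu\geq L$ has height at least $L-s$, so it can be absorbed into the remainder. Every other term has its center in $\mathcal A_L(p)$, and we rotate it as above with $\xi_0=\xi(s)$. The new terms satisfy the same inequalities, and we treat them in the same way. This process stops, because each generation increases the weight by at least the smallest mass of an active degree. At the end all heights are at least $d_0$. Since heights are $1$-Lipschitz in $\xi$, the claim remains true up to $s+d_0/2$. After finitely many such steps we reach the end of the path. Hence every expression is resurgent.\\

\emph{Step 4: the singularities.} Let $\omega_0\in\C^\times$ and take $L>|\omega_0|+1$. After a rotation we may assume that $\omega_0>0$. Choose a path of length less than $L$ that runs just below the real axis, stays in the strip $0\leq\re\xi<\omega_0$, and ends very close to $\omega_0$. We take it closer to the axis than all non-real points of $\mathcal A_L(p)$.

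We run Step 3, but leave untouched the terms of \eqref{rep} centered at $\omega_0$ or on the negative real axis. Their heights stay positive along the path. If a term has its center and direction in the upper half-plane, then it is only rotated through directions in $(0,\pi)$, and the terms it creates have the same property. The lower half-plane is analogous. A term of \eqref{rep} with positive real center starts at $\theta_j=0$ with index $j$, that is, on the upper side of this ray. Because the path lies below the axis, it is rotated into $(0,\pi)$ without crossing the ray. So it too creates only terms centered in the upper half-plane.

Consequently no new term has a real center. After a last rotation, every term whose center is not $\omega_0$ is holomorphic near $\omega_0$, and so is the remainder. By \eqref{major} we conclude that
\begin{equation}
\Delta^+_{\omega_0}\varphi=\varphi^{\omega_0},
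\end{equation}
where the right hand side is zero if $\omega_0$ does not occur in \eqref{subst}.\\

\emph{Step 5: conclusion.} We have shown that $\mathfrak S_\ell$ acts on all expressions by the substitution $f\to S_\ell(p)f$. This contains the first identity in \eqref{stokes}. It follows that $\mathfrak S_\ell^n$ acts by $f\to S_\ell(p)^nf$ for all $n\geq0$. On both sides the coefficient of each $e^{-\omega/\ep}$ is a polynomial in $n$. Differentiating at $n=0$ for $\varphi=\log[1]$ gives the second identity.
\end{proof}

The alien derivatives can be written explicitly. With $t=Z_\alpha$ and $m=\langle\alpha,\gamma\rangle$, formula \eqref{shift} gives
\begin{equation}\label{E}
\mathcal E_\gamma:=e^{A_\gamma/\ep}\,\frac{e^{x_\gamma}f}{f}=e^{\pi im\,\partial_tZ_\gamma}\big(1+O(\ep)\big).
\end{equation}
Combining \eqref{stokes} with \eqref{S} and \eqref{S1}, we obtain the formulas predicted in \cite{GM,IM,AMP}, with the DT invariants as Stokes constants.

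\begin{cor}\label{alien}
If $b^2\notin\Q$, then
\begin{equation}
\Delta_\omega F=\sum_\pm\ \sum_{b^{\pm1}A_\gamma=\omega}\frac{\bOm_p(\gamma,y_\pm)}{y_\pm-y_\pm^{-1}}\,\mathcal E_{b^{\pm1}\gamma}.
\end{equation}
If $b=1$, then
\begin{equation}\label{alien1}
\Delta_\omega F=\sum_{A_\gamma=\omega}\frac{\bOm_p(\gamma,1)}{2\pi i}\,\Big[1+\frac{A_\gamma}{\ep}-m\ep\,\partial_t(F_1^\alpha+F)\Big]_{t\to t+m\ep}\,\mathcal E_\gamma .
\end{equation}
\end{cor}

\subsection{Consequences for the Gromov-Witten potential}

We now specialize to local $\PP^2$ and $b=1$, and write $\bOm_\tau(\gamma)=\bOm_\tau(\gamma,1)$.

\begin{cor}\label{gw}
Let $F_g(\tau)$ be the GW potentials without constant maps. For every $\tau\in\HH$ the series $F=\sum_{g\geq2}F_g(\tau)(2\pi\ep)^{2g-2}$ is resurgent, and
\begin{equation}
\Delta_\omega F=-\frac1\ep\sum_{A_\gamma(\tau)=\omega}\bOm_\tau(\gamma)\,Z_\gamma(\tau)\,e^{3\pi ir(r\tau-d)}+O(1).
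\end{equation}
For $\tau$ outside a countable set, the numbers $F_g(\tau)$ therefore determine $\bOm_\tau(\gamma)$ for all $\gamma\notin\Z\delta$.
\end{cor}

\begin{proof}
By Propositions \ref{p2geom} and \ref{isgw} we can apply Theorem \ref{main} and \eqref{alien1} in the frame $\alpha_\infty$. There $m=-3r$ and $\partial_TZ_\gamma=d-r\tau$. For each non-zero $\gamma\in\Gamma$ the function $Z_\gamma$ has at most countably many zeros. Outside these points the map $\gamma\mapsto A_\gamma(\tau)$ is injective, so each sum has at most one term.
\end{proof}

\begin{cor}\label{asym}
Let $\tau\in\HH$, let $\alpha$ be a frame at $\tau$, and let $\mu$ be the smallest mass of an active class. As $g\to\infty$,
\begin{equation}\label{large}
F_g^\alpha(\tau)=\frac{(2g-2)!}{4\pi^2}\Big(\sum_{|A_\gamma|=\mu}\frac{\bOm_\tau(\gamma)\,e^{\pi im\,\partial_tZ_\gamma}}{(2\pi A_\gamma)^{2g-2}}+O\big(g^{-1}(2\pi\mu)^{-2g}\big)\Big).
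\end{equation}
In particular, in the orbifold frame $\alpha=(1,\overline{\tau}_o,0)$,
\begin{equation}\label{orb}
F_g^\alpha(\tau_o)=(-1)^{g-1}\,\frac{3e^{-\sqrt3\,\pi}}{2\pi^2}\,(2g-2)!\,\Big(\frac{3}{4\pi^2}\Big)^{2g-2}\big(1+O(g^{-1})\big).
\end{equation}
\end{cor}

\begin{proof}
Apply \eqref{CH} to $\varphi=F$ with $k=2g-2$ and $L>\mu$. Only the summands of \eqref{phijump} with $|\omega|=\mu$ contribute at the stated order. For them $\varphi^\omega=\Delta_\omega F$, whose leading term is given by \eqref{E} and \eqref{alien1}. Now use $\int_0^{\omega\infty}e^{-\omega/\ep}\ep^{-k-2}\dd\ep=k!\,\omega^{-k-1}$.

At $\tau_o$ the lightest active classes are the six classes $\pm[E_i]$, with $\bOm=1$ and $Z=\mp1/3$. Each of them has $|d-r\tau_o|^2=1/3$, so
\begin{equation}
\pi im\,\partial_tZ_\gamma=\frac{3\pi i\,|d-r\tau_o|^2}{\overline\tau_o-\tau_o}=-\sqrt3\,\pi .
\end{equation}
This gives \eqref{orb}.
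\end{proof}

\begin{rem}
By the crepant resolution theorem of \cite{CI}, the orbifold frame computes the GW potential of $[\C^3/\Z_3]$, up to the constant that we have dropped. The asymptotics \eqref{orb} was predicted in \cite{GM}.
\end{rem}

\section{Closing remarks}

We have shown that the divergence of the topological string series of local $\PP^2$ encodes its non-flavor BPS spectrum. This is the part of the spectrum that enters the GMN equations. So for this geometry the topological string does supply the input of the hyperk\"ahler construction, as was hoped for in \cite{AST}.\\

Local $\PP^2$ entered the proof only through Propositions \ref{p2geom} and \ref{isgw} and the choice of genus one potential. Theorem \ref{main} applies to any other geometry for which the conditions of Definition \ref{geom} can be verified, and the other local del Pezzo surfaces at fixed generic masses are natural candidates. We have not treated the Nekrasov-Shatashvili limit $b\to0$. In that limit the gluing problem becomes non-linear, and it should relate the quantum periods directly to the conformal limit of the GMN coordinates.\\

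For compact threefolds the uniqueness in Proposition \ref{formal} fails, since the $F_g$ are then sections of line bundles whose degrees grow with $g$. The conifold gap is now known for the quintic \cite{CGYZ}, but our method would need a further boundary condition at large volume that determines the holomorphic ambiguity in all genera.

\appendix

\section{A perturbed Cousin problem}

We use the notion of operator from Section \ref{sec:operators}. Let $\{U_i\}$ be a finite open cover of $\PP^1$ with $p_\infty\in U_0$. Let $R_{ij}$ be operators on neighborhoods of $\overline U_i\cap\overline U_j$ such that
\begin{equation}
R_{ij}=1+O(\ep),\qquad R_{ij}R_{jk}\equiv R_{ik}\quad\text{near }\overline U_i\cap\overline U_j\cap\overline U_k .
\end{equation}
Choose $V_i\Subset U_i$ that still cover $\PP^1$, with $p_\infty\in V_0$. For $h=(h_i)\in\bigoplus_iH^\infty(U_i)$ put
\begin{equation}
(\mathsf dh)_{ij}:=h_i-R_{ij}h_j\in H^\infty(U_i\cap V_j).
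\end{equation}
The operators $R_{ij}$ shrink domains, so a naive iteration is not available. The asymmetric overlaps $U_i\cap V_j$ allow us to recover the lost domain, as in the classical proof of Leray's theorem.

\begin{lem}\label{cousin}
For small $\ep\in\Sigma_\vartheta$ the following holds.
\begin{itemize}
\item[(a)] Every $h$ satisfies $\|h\|\leq C(\|\mathsf dh\|+|h_0(p_\infty)|)$, with $C$ independent of $\ep$.
\item[(b)] There is a bounded family $h(\ep)$, holomorphic in $\ep$, with $h_0(p_\infty)=1$ and $\|\mathsf dh\|=O(e^{-L/|\ep|})$.
\end{itemize}
\end{lem}

\begin{proof}
Choose a partition of unity $\chi_k$ with $\operatorname{supp}\chi_k\subset V_k$ and $\chi_0(p_\infty)=1$. Since $H^1(\PP^1,\mathcal O)=0$, the Cauchy-Green formula gives a bounded right inverse $\bar\partial^{-1}$ of $\bar\partial$, from bounded measurable $(0,1)$-forms to continuous functions vanishing at $p_\infty$.

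Given $h$, put $e=\mathsf dh$ and $g_i=\sum_k\chi_ke_{ik}$. This is a smooth function on all of $U_i$, and both $g_i$ and $\bar\partial g_i$ are $O(\|e\|)$. Let $\beta=\sum_j\chi_j\bar\partial g_j$. Let $\beta_i$ be the form equal to $\bar\partial g_i$ on $U_i$ and to $\beta$ elsewhere. Define
\begin{equation}
(\Pi h)_i:=h_i-g_i+\bar\partial^{-1}\beta_i .
\end{equation}
This function is holomorphic on $U_i$. So $\Pi$ is a bounded linear endomorphism of $\bigoplus_iH^\infty(U_i)$, holomorphic in $\ep$, and
\begin{equation}\label{A1}
\|\Pi h-h\|\leq C\|\mathsf dh\| .
\end{equation}
If all $R_{ij}$ are replaced by $1$, then $h_i-g_i$ is the global function $g=\sum_k\chi_kh_k$ and $\beta_i=-\bar\partial g$. In that case $\Pi$ becomes the rank one projection $\Pi_0$ that sends $h$ to the constant $h_0(p_\infty)$. Hence
\begin{equation}\label{A2}
\|\Pi-\Pi_0\|=O(\ep).
\end{equation}
Part (a) follows from \eqref{A1} and \eqref{A2}.

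Put $\kappa=|\ep|\,\|e\|+e^{-L/|\ep|}\|h\|$. The closure of $U_i\cap V_j\cap\operatorname{supp}\chi_k$ is a compact subset of $U_j\cap V_k$, which is the domain of $e_{jk}$. On $U_i\cap V_j\cap\operatorname{supp}\chi_k$ we therefore have
\begin{equation}
e_{ik}-e_{ij}=R_{ij}h_j-R_{ik}h_k=R_{ij}e_{jk}+O(\kappa)=e_{jk}+O(\kappa).
\end{equation}
Multiply by $\chi_k$ or by $\bar\partial\chi_k$ and sum over $k$. On $U_i\cap V_j$ this gives
\begin{equation}
g_i-g_j=e_{ij}+O(\kappa),\qquad\bar\partial g_i-\bar\partial g_j=O(\kappa).
\end{equation}
The second relation implies $\beta_i-\beta=O(\kappa)$ everywhere. Using \eqref{A1} and $R_{ij}=1+O(\ep)$ once more, we obtain
\begin{equation}\label{A3}
(\mathsf d\,\Pi h)_{ij}=e_{ij}-(g_i-g_j)+\bar\partial^{-1}(\beta_i-\beta_j)+O(\kappa)=O(\kappa).
\end{equation}

By \eqref{A2}, $\Pi$ has a simple isolated eigenvalue $1+O(\ep)$, whose Riesz projection is holomorphic in $\ep$ and equal to $\Pi_0+O(\ep)$. Apply this projection to the constant $1$ and normalize at $p_\infty$. The result is a bounded holomorphic family of eigenvectors $h(\ep)$. For it, \eqref{A3} reads
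\begin{equation}
(1+O(\ep))\,\|\mathsf dh\|\leq C\big(|\ep|\,\|\mathsf dh\|+e^{-L/|\ep|}\big),
\end{equation}
which proves (b).
\end{proof}

\end{document}
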